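\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Ka}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Distinct distances in three dimensions]{On the number of distinct distances in three dimensions over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $N$ points in three-space over a field of characteristic $p\neq2$ determine at least $\min(N^{2/3},p)^{1-o(1)}$ distinct distances, provided that $O(N^{1/3})$ of them lie on any isotropic line and $O(N^{2/3})$ on any isotropic cone or semi-isotropic plane. The exponent $2/3$ is optimal, and some restriction on isotropic subsets is necessary. In positive characteristic the known exponent was $1/2$.

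In $\F_p^3$ this gives the Erd\H os--Falconer exponent $3/2$ for such sets. The restrictions can be dropped if no two points are at distance zero, so we also obtain a short algebraic proof of the theorem of Tidor, Yu and Zakharov in $\R^3$.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\F$ is a field of characteristic $p\ne2$, with $p=\infty$ standing for characteristic zero. We pass to the algebraic closure once and for all. The notations $X\ll Y$, $Y\gg X$ and $X=O(Y)$ mean that $X\le CY$ for a constant $C$. For $x\in\F^3$ put $Q(x)=x\cdot x$. Up to coordinates, this is the only non-degenerate ternary quadratic form. The distance set of a finite $S\subset\F^3$ is
$$\Delta(S)=\{Q(a-b):\,a,b\in S\}.$$
A nonzero vector with $Q(x)=0$ is \emph{isotropic}, and so is any line in its direction. A plane is \emph{semi-isotropic} if its normal is isotropic. A \emph{sphere} is a surface $Q(x-o)=\rho$, called an \emph{isotropic cone} when $\rho=0$.

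\medskip
Erd\H os \cite{Er} noted that a cubic grid of $N$ points in $\R^3$ has $O(N^{2/3})$ distances, and this is conjectured to be the minimum. The planar theorem of Guth and Katz \cite{GK}, combined with work of Solymosi and Vu \cite{SV}, gave the exponent $3/5$. In 2026 Tidor, Yu and Zakharov \cite{TYZ} proved the bound $N^{2/3-o(1)}$, and a preprint of OpenAI \cite{OA} gives $\gg_d N^{2/d}$ in $\R^d$ for all $d\geq3$. Both results concern real Euclidean space.

In positive characteristic, Rudnev \cite[Theorem 17]{Ru} used his point-plane theorem to obtain $\gg\min(N^{1/2},p)$ distances for any set not contained in a semi-isotropic plane. For large sets, Iosevich and Rudnev \cite{IR} showed that $Cp^2$ points in $\F_p^3$ determine all distances, and sets with much isotropic structure show that the exponent $2$ is sharp \cite{HIKR}. Recently Lewko \cite{Le} extended the Szemer\'edi--Trotter theorem to all fields (see also \cite{MX}), and Pham, Shen, Tran and Xue \cite{PSTX} settled the planar distance problem up to logarithms. As far as we know, the three-dimensional exponent has remained at $1/2$.

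This paper reaches the exponent $2/3$. We use three incidence theorems.

\begin{theorem}[{Lewko \cite[Theorem 1]{Le}}]\label{st}
The number of incidences between $m$ points and $n$ lines in a plane is $O((mn)^{2/3}+m+n+mn/p)$.
\end{theorem}

\begin{theorem}[{Rudnev \cite[Theorem 3*]{Ru}, dual form}]\label{pp}
Take $m$ points and $n\geq m$ planes in $\Pro^3$, with $m=O(p^2)$. Let $L^*$ be a finite set of lines, and let every other line contain at most $k^*$ of the points. Then there are $O(n\sqrt m+k^*n)$ incidences $x\in\Pi$ for which no $\ell\in L^*$ satisfies $x\in\ell\subset\Pi$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{PSTX} and \cite[Corollary 40]{Ko}}]\label{gk}
Take $n<p^2/6$ lines in $\Pro^3$, at most $s$ of them in any plane. For $k\geq3$, the number of points on at least $k$ of the lines is
$$O\left(\frac{n^{3/2}+ns}{k^2}+\frac nk\right).$$
If every plane and quadric contains $O(\sqrt n)$ of the lines, then $O(n^{3/2})$ points lie on two or more of them.
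\end{theorem}

\section{Main results}

\begin{theorem}\label{main}
Let $S\subset\F^3$ be a set of $N$ points, with at most $k_1$ on any isotropic line and at most $k_2$ on any isotropic cone or semi-isotropic plane. Then for every $\eps>0$,
$$|\Delta(S)|\gg_\eps\min\left(N^{2/3},\ \frac N{k_1},\ \frac{N^2}{k_2^2},\ p\right)^{1-\eps}.$$
\end{theorem}

So one gets $\min(N^{2/3},p)^{1-\eps}$ distances as soon as $k_1\ll N^{1/3}$ and $k_2\ll N^{2/3}$. The cubic grid meets these conditions and shows that the bound is optimal up to $\eps$.

\begin{corollary}\label{nonull}
If no two of the $N$ points of $S\subset\F^3$ are at distance zero, then $|\Delta(S)|\gg_\eps\min(N^{2/3},p)^{1-\eps}$.
\end{corollary}

\begin{corollary}\label{falc}
Let $S\subset\F_p^3$ satisfy $|S|\geq p^{3/2}$, $k_1\ll|S|/p$ and $k_2\ll|S|/\sqrt p$. Then $|\Delta(S)|\gg_\eps p^{1-\eps}$.
\end{corollary}

Section \ref{tight} shows that under Rudnev's hypothesis alone his exponent $1/2$ cannot be improved. Our conditions on $k_1,k_2$ may still be stronger than necessary. We have not been able to replace them by the assumption that no semi-isotropic plane contains half of $S$. Also, our bound is not pinned, and we give no explicit dependence on $\eps$. Over $\R$ it is quantitatively weaker than \cite{TYZ,OA}.

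\medskip
Here is an outline of the proof. Few distances mean many pairs of points of $S\times S\subset\F^6$ that are null for a split quadratic form. Following \cite{ES,BES}, each point of $S\times S$ becomes a three-space, and null pairs become three-spaces meeting in a line. We take a polynomial of least degree vanishing on all these three-spaces. On one of them its gradient is a nonzero vector field, tangent to all the lines of intersection. This confines the lines to a few ruled surfaces, a few planes, or one line congruence. Ruled surfaces and congruences are excluded directly. Planes correspond to isometries mapping more than $N^{2/3}$ points of $S$ into $S$. To exclude these we take an extremal isometry and run the same argument in the opposite orientation. Theorem \ref{pp} then forces the matched points onto a cone, and Theorem \ref{gk}, applied at its vertex, gives a contradiction.

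The plan owes much to \cite{TYZ}, which already has the six-dimensional setting, the reductions concerning planes, spheres, curves and collinear points, the division into ruled surfaces and planes, and the use of both orientations. The main new ingredients are Proposition \ref{field}, which replaces the analysis of flats in varieties of high degree there, and the argument of Section \ref{rich}.

\section{Geometric set-up}

\subsection{Background}
Give $W=\F^3\times\F^3$ the form $Q(a)-Q(c)$. Points $z=(a,c)$ and $w=(b,d)$ form a \emph{null pair} if $Q(a-b)=Q(c-d)$. An affine subspace is \emph{null} if all its pairs are, and a null three-space is called a \emph{flat}.

In the coordinates $x=a+c$, $y=a-c$ the form is $x\cdot y$. Hence the null directions make up the Klein quadric $\Ka\subset\Pro^5$, whose points are the lines of $\Pro^3$, with orthogonal points being intersecting lines. Corresponding to the two rulings of $\Ka$ by planes, flats come in two \emph{signs}, which are interchanged by $(a,c)\mapsto(a,-c)$. Thus the null lines through $z$ are the lines of a projective three-space, the \emph{link} of $z$. The flats through $z$ of one sign are its points, those of the other sign are its planes, and we may choose which are which. A null plane lies in exactly one flat of each sign. Flats of opposite signs that share a line meet in a null plane.

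A flat is \emph{proper} if it is the graph of an isometry of $\F^3$. An improper flat contains directions $(\mu,0)$ and $(0,\mu')$ with $\mu,\mu'$ isotropic. It lies in the product of two semi-isotropic planes with these normals, and its fibres over either factor are isotropic lines. It is specified by these two planes, its sign and one of its points.

We compactify $W$ to a quadric in $\Pro^7$ by $(a,c)\mapsto(1:a:c:Q(a)-Q(c))$. Null subspaces become projective subspaces, and points at infinity have links too. The points $(a,c)$ joined to a given point of the quadric by a null line satisfy a nontrivial equation
\begin{equation}\label{perp}
\alpha\,(Q(a)-Q(c))+\lambda\cdot a+\lambda'\cdot c+\alpha'=0.
\end{equation}

We need the standard facts about lines on an irreducible surface of degree $\delta<p$; see \cite[Theorem 13 and Section 7]{Ko}. If the surface is not ruled, it has $O(\delta^2)$ lines. If it is ruled and not a plane, then all but at most two of its lines are generators, and these form a curve of degree $O(\delta)$ in $\Ka$.

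\subsection{Null pairs give lines tangent to a vector field}

\begin{proposition}\label{field}
Fix a sign. Let $Z\subset W$ have $n$ points, and suppose that $e=Cn^{1/3}$ satisfies $3e<p$, where $C$ is a large absolute constant. Then $Z$ can be ordered so that, for each $z$, the directions of the null lines joining $z$ to later points are covered by the following subsets of $\Ka$:
\begin{itemize}
\item[(i)] $O(e^2)$ points;
\item[(ii)] a curve of degree $O(e)$;
\item[(iii)] $O(e)$ planes, corresponding to flats of the given sign;
\item[(iv)] a surface of degree at most $4$;
\item[(v)] the set of directions orthogonal to one null direction.
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to find one $z$ whose null directions to all other points are so covered, since we can then remove $z$ and repeat. To $z=(x,y)$ attach
$$F_z=\{(\omega,\tau)\in\F^3\times\F^3:\ \tau=y-\omega\times x\}.$$
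If $z'=(x',y')$ forms a null pair with $z$ and $x'\neq x$, then $F_z$ and $F_{z'}$ meet over the line $\omega\times(x'-x)=y'-y$. This identifies the $\omega$-space with an affine chart in the link of $z$, and we may assume that its planes have the given sign. Directions with $x'=x$ belong to the plane at infinity.

Since $\binom{e+6}6>n\binom{e+3}3$, a nonzero polynomial of degree at most $e$ vanishes on every $F_z$. Let $\Phi$ be one of least degree. It has a nonzero partial derivative, so by minimality $\nabla\Phi$ is not identically zero on some $F_z$. Differentiating along $F_z$ gives
$$\nabla_\omega\Phi=x\times\nabla_\tau\Phi\qquad\text{on }F_z.$$
Hence $\nabla_\tau\Phi$ restricts on $F_z$ to a nonzero vector field of degree less than $e$ in $\omega$. Subtracting the same identity for $z'$ gives $(x'-x)\times\nabla_\tau\Phi=0$ on $F_z\cap F_{z'}$. So the field is tangent to each of our lines.

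Write the field as $fv$, where the components of $v$ have no common factor, and let $D_v$ denote differentiation along $v$. Lines in the surface $f=0$ are covered by (i)--(iii). On each remaining line $v\times D_vv=0$. Unless this holds identically, these lines lie on a surface of degree at most $2e$, and we are done.

Suppose then that $v\times D_vv=0$ identically and, say, $v_3\neq0$. The field $v/v_3$ is annihilated by differentiation along itself. By Taylor's formula, $v(\omega+tv(\omega))\times v(\omega)$ vanishes to order at least $p$ in $t$. Its degree in $t$ is less than $p$, so it is zero. Let $\phi(\omega)$ be the line through $\omega$ in the direction $v(\omega)$. We have shown that $\phi$ is constant along $\phi(\omega)$. Its image is therefore dense in an irreducible surface $\Sigma\subset\Ka$, and the variety $U=\{(\ell,\omega):\ell\in\Sigma,\ \omega\in\ell\}$ maps birationally to $\Pro^3$. All our remaining lines belong to $\Sigma$, apart from at most $e^2$ on which $v$ vanishes. What follows is a part of Kummer's classification of congruences of order one (see \cite{Ra}).

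Let $m$ be the number of lines of $\Sigma$ in a general plane $H$. Parametrise $\Sigma$ by a second general plane $H'$. The lines in $H$ then correspond to zeros, on $H\cap H'$, of the component of $v$ normal to $H$. Their multiplicities are at most $e<p$, and so equal $1$. Thus $\deg\Sigma=m+1$, and $m\le3$ gives (iv).

Let $m\geq4$, and let $\Gamma\subset\Pro^3$ be the indeterminacy locus of $\phi$, of dimension at most one. The lines in $H$ are general in $\Sigma$ and can meet one another only on $\Gamma$. A general line of $\Sigma$ meets $\Gamma$ at most twice. Indeed, the Jacobian of $U\to\Pro^3$ is a nonzero quadratic along the line, and it vanishes at these points because the preimage of $\Gamma$ is contracted. Four or more coplanar lines, each carrying at most two intersection points, are concurrent. So the lines in $H$ pass through a point of $H\cap\Gamma_1$, where $\Gamma_1$ is an irreducible curve in $\Gamma$. The pairs $(H,\omega)$ with $\omega\in H\cap\Gamma_1$ form an irreducible variety. Hence for general $H$ the lines pass through every point of $H\cap\Gamma_1$. Thus $\Gamma_1$ is a line, met by all lines of $\Sigma$, which is (v).
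\end{proof}

\subsection{Intersections of cones}
The next lemma is a variant of the trisecant lemma.

\begin{lemma}\label{twocones}
Let $K_1,K_2\subset\F^3$ be cones of degree at most $\delta$, where $\delta^2<p$, with distinct vertices and no planar components. Let $\Gamma$ be a component of $K_1\cap K_2$ that is not a line. There are at most $2\delta^3$ points $x$ such that the cone over $\Gamma$ with vertex $x$ is not a plane and its general generator meets $K_1\cap K_2$ in two or more points other than $x$.
\end{lemma}

\begin{proof}
If all tangents of an irreducible curve of degree less than $p$ are coplanar with a line $T$, then the curve lies in a plane containing $T$. This is because projection from $T$ has zero differential on the curve.

Let $f_i$ be the reduced equation of $K_i$. A general point of a nonlinear component $\Gamma'$ of $K_1\cap K_2$ is smooth on both cones. The two tangent planes there differ, since otherwise $\Gamma'$ would lie in a plane through both vertices, and this plane would be a component of $K_1$. So $\nabla f_1\times\nabla f_2$ gives the tangent direction of $\Gamma'$.

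Fix a generic point $\zeta$ of $\Gamma$ over an extension field, with tangent line $T$. Given $x$ as in the statement, let $\zeta'$ be a further point of $K_1\cap K_2$ on the line $x\zeta$. The only $\F$-point of this line is $x$. Hence $\zeta'$ determines $x$, and $\zeta'$ is generic on a component $\Gamma'$. This component lies on the cone over $\Gamma$ and is not a generator, so it is not a line. Both $T$ and the tangent at $\zeta'$ lie in the tangent plane to that cone along $x\zeta$.

Coplanarity with $T$ of the line through $\zeta'$ in the direction $\nabla f_1\times\nabla f_2$ is an equation of degree at most $2\delta$ in $\zeta'$. If it held on all of $\Gamma'$, then $\Gamma'$ would span a plane containing $T$. That plane would be defined over $\F$, and so would contain $\Gamma$ and $x$, which is excluded. By B\'ezout's theorem there are at most $2\delta\cdot\delta^2$ choices for $\zeta'$.
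\end{proof}

\section{Counting by dimension}

\subsection{First reductions}
Fix a small $\eps>0$. We shall show that there is no sequence of fields and sets $S$ with $N\to\infty$ and
\begin{equation}\label{contr}
p\geq N^{2/3+\eps},\qquad k_1\ll N^{1/3},\qquad k_2\ll N^{2/3},\qquad|\Delta(S)|\le N^{2/3-\eps}.
\end{equation}

This implies Theorem \ref{main}. Let $X$ be the minimum in that theorem, put $n=X^{1/(2/3+\eps)}$, and keep each point with probability $n/2N$. On average an isotropic line retains at most $n^{1/3}$ points, and an isotropic cone or semi-isotropic plane at most $n^{2/3}$. Under $x\mapsto(1:x:Q(x))$ each of these is a linear section, so the points retained on it lie in the span of at most four of them. Chernoff's inequality and a union bound over quadruples of retained points give a subset of size between $n/4$ and $n$ satisfying the first three conditions of \eqref{contr}. It has $\gg_\eps n^{2/3-\eps}\geq X^{1-3\eps}$ distances.

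From now on assume \eqref{contr}, with $N$ large.

\begin{lemma}
After deleting at most half of $S$, the following hold.
\begin{itemize}
\item[(S1)] Every plane or sphere contains $O(N^{2/3})$ points of $S$, and every isotropic line contains $O(N^{1/3})$.
\item[(S2)] Every curve of degree $\delta$ contains $O(\delta N^{2/3})$ points of $S$.
\item[(S3)] Every point of $S$ lies on $O(1)$ lines that contain more than $N^{1/3}\log N$ points of $S$.
\end{itemize}
\end{lemma}

\begin{proof}
For (S1) we repeat the argument of \cite{GK,PSTX}. Suppose $M=\lceil N^{2/3}\rceil$ points lie on a sphere of nonzero radius, centred at the origin, or in a plane that is not semi-isotropic, identified with $\F^2$. Send a pair $(a,c)$ of them to $(a:c)$ in the first case, and to $(1:a:c:Q(a)-Q(c))$ in the second. This is an at most two-to-one map to a Klein quadric, under which null pairs become intersecting lines.

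A plane in this quadric contains $O(M)$ images, since these come from the graph of an isometry or from $O(1)$ products of isotropic lines. So does a conic, since it has $O(1)$ images with a given $a$ unless $a$ is constant on it, up to sign. Thus each point, plane or quadric of $\Pro^3$ carries $O(M)$ of the lines. Theorem \ref{gk} gives $O(M^3\log M)$ null pairs. By Cauchy--Schwarz there are $\gg M/\log M$ distances, contradicting \eqref{contr}.

For (S2), fix $a\in S$. An irreducible curve either lies on a sphere about $a$, or meets each of the $|\Delta(S)|$ relevant spheres about $a$ at most $2\delta$ times.

For (S3), inclusion-exclusion and (S1) show that a plane contains at most $N^{1/3}$ of the lines in question. Summing Theorem \ref{gk} over $k$, any $\lceil N^{2/3}\rceil$ or fewer of them have $O(N)$ incidences with $S$. Hence there are fewer than $N^{2/3}$ such lines, with $O(N)$ incidences in all. Now apply Markov's inequality.
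\end{proof}

\subsection{Coarse dimension}
To avoid repeated pigeonholing we use Hrushovski's coarse dimension; see \cite{Hr} and \cite[Section 2.1]{BB}. Equip each field with $S$, the integers, all hereditarily finite sets built from these, the cardinality function and a well-ordering. Pass to a nonprincipal ultraproduct. Points, lines, varieties and hyperfinite families of them are elements of this structure. Theorems about finite sets transfer to it, and choices can be made definably. The new field has characteristic zero, but the nonstandard integer $p$ still bounds degrees. Taking standard parts of logarithms, put
$$\pi=\log_Np\geq2/3+\eps.$$

For a countable set $B$, let $[x|B]$ be the infimum of $\log_N|X|$ over hyperfinite sets $X\ni x$ definable from $B$. It is finite for all the objects we use. A \emph{copy of $x$ over $B$} is an element with the same type over $B$. The following properties are standard.
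\begin{itemize}
\item $[xy|B]=[x|B]+[y|Bx]$, and $[x|B]$ does not increase as $B$ grows.
\item Each nonempty $B$-definable hyperfinite $X$ has an element with $[x|B]=\log_N|X|$.
\item If $B\subset B'$, then $x$ has a copy $x'$ over $B$ with $[x'|B']=[x|B]$.
\end{itemize}
So $[\,\cdot\,|\,\cdot\,]$ obeys the Shannon inequalities. We often omit the base $B$; each lemma of this section holds over any base. Put $I(x;y)=[x]-[x|y]$. Call $x,y$ \emph{independent} if $I(x;y)=0$, and say that $y$ \emph{determines} $x$ if $[x|y]=0$. If $y_1,\dots,y_j$ are independent copies of $y$ over $x$, then
\begin{equation}\label{cs}
[x|y_1\dots y_j]\geq[x]-jI(x;y),
\end{equation}
and the $y_i$ are distinct unless $x$ determines $y$.

\begin{lemma}\label{inc}
The following statements and their duals hold in $\Pro^3$.
\begin{itemize}
\item[(a)] If a point $x$ lies on a line $\ell$, and $[x|\ell],[\ell|x]>0$, then
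$$I(x;\ell)\geq\min([x|\ell]+[\ell|x],\ \pi).$$
\item[(b)] Let $x,y$ be independent copies of a point, with $[x]>0$, and let $\ell$ join them. Then $[x|\ell]=[y|\ell]$, and either $[\ell]=0$ or $[\ell|x]=[x]-[x|\ell]\geq\min([x],\pi)$.
\item[(c)] Let a point $x$ lie in a plane $\Pi$, with $[x]\le[\Pi]$, $[x]<2\pi$ and $[x|\Pi]>[x]/2$. Then there is a line $\ell$ with $x\in\ell\subset\Pi$, $[\ell|x]=0$ and $[x|\ell]>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) After a generic projection, Theorem \ref{st} gives
$$[x\ell]\le\max\left(\tfrac23([x]+[\ell]),\ [x],\ [\ell],\ [x]+[\ell]-\pi\right).$$
The hypothesis excludes the two middle terms, and the other two give the claim.

(b) Let $k=\max([x|\ell],[y|\ell])$, so that $[\ell]\geq2[x]-2k$. If $k>0$, two independent copies over $\ell$ of the point attaining $k$ span $\ell$, so $[\ell]+2k\le2[x]$. Hence in all cases $[\ell]=2[x]-2k$, $[x|\ell]=[y|\ell]=k$ and $[\ell|x]=I(x;\ell)=[x]-k$. If $0<k<[x]$, apply (a).

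(c) For small $\eta>0$, enclose $x$ and $\Pi$ in definable sets of sizes at most $N^{[x]+\eta}$ and $N^{[\Pi]+\eta}$. Call the first one $P$, and let $L^*$ consist of the lines with more than $2\sqrt{|P|}$ points of $P$. There are $O(\sqrt{|P|})$ of these, with $O(|P|)$ incidences. By Theorem \ref{pp} some $\ell\in L^*$ has $x\in\ell\subset\Pi$. It satisfies $[\ell]\le([x]+\eta)/2$ and $[\ell|x]\le\eta$. Two different such lines would span $\Pi$, whereas $[\Pi|x]\geq[x|\Pi]>0$. So $\ell$ is the same for all small $\eta$.
\end{proof}

\begin{lemma}\label{meet}
Let $\ell,\ell'\subset\Pro^3$ be independent intersecting lines, neither of which lies in a plane determined by the base. Then either both pass through a point determined by the base, or they belong to opposite rulings of a smooth quadric determined by the base.
\end{lemma}

\begin{proof}
View $\ell,\ell'$ as points of $\Ka\subset\Pro^5$. Let $U$ be a smallest projective subspace that contains $\ell$ and is independent of it. By \eqref{cs}, the intersection of two independent copies of $U$ over $\ell$ has the same properties. So the copies coincide, and $[U]=[U|\ell]=0$. Define $U'$ likewise. Minimality gives first $U\subset\ell'^\perp$ and then $U'\subset U^\perp$.

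By hypothesis neither $U$ nor $U'$ is a point or a line, so both are planes and $U'=U^\perp$. If $U\subset\Ka$, then $U=U'$ consists of the lines through a point. Otherwise $U\cap\Ka$ is a conic, smooth by minimality, and $U,U^\perp$ cut out the two rulings of a smooth quadric.
\end{proof}

\subsection{Pairs of points of $S$}
In the next three lemmas $x,y\in S$ are independent copies of a point with $r=[x]>2/3$. Call the pair \emph{good} if the line $xy$ determines $x$ and $y$.

\begin{lemma}\label{good}
The copies can be chosen to form a good pair.
\end{lemma}

\begin{proof}
Take three independent copies, and suppose that no two form a good pair. By (S2) they span a plane $\Pi$. Let $x$ be the one with the largest value $\alpha=[x|\Pi]$. Then $[\Pi]+3\alpha\geq3r$, and $\alpha\le2/3$ by (S1). For either side $m$ of the triangle through $x$, the plane $\Pi$ is spanned by $m$ and an independent point, so $[x|m\Pi]=[x|m]>0$. A line through $x$ determined by $\Pi$ would thus coincide with both sides, so there is none.

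Let $x_1,x_2,x_3$ be independent copies of $x$ over $\Pi$, and let $\ell=x_1x_2$. Then $[\ell|\Pi]>0$, and Lemma \ref{inc}(b) over $\Pi$ gives $[x_1|\ell\Pi]=0$. Also $x_3\notin\ell$, since otherwise \eqref{cs} would give $[\ell|\Pi]=0$. So the new triple spans $\Pi$, has $[x_1x_2x_3]\geq3r$, and is independent. Hence $[x_1|\ell]=[x_1|\ell x_3]=0$, and $x_1,x_2$ is good.
\end{proof}

\begin{lemma}\label{cones}
If $y$ lies on an irreducible cone $K$ with vertex $x$ and degree $N^\gamma$, then $[y|xK]\le2/3+\gamma$.
\end{lemma}

\begin{proof}
Suppose $[y|xK]>2/3+\gamma+\eta$ with $\eta>0$. Take a definable $X\subset S$ containing $y$, with $|X|\le N^{r+\eta/2}$. For as long as possible, pick irreducible cones with vertex $x$, each covering at least $N^{2/3+\eta}$ times its degree new points of $X$. Their union $K_x$ is definable from $x$ and contains $y$. It has no planar component by (S1), and its degree is at most $N^\beta$, where $\beta=r-2/3-\eta/2<r/3$.

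Let $x_1,x_2$ be independent copies of $x$ over $y$, with unions $K_1,K_2$. Let $\Gamma$ be a component of $K_1\cap K_2$ through $y$. It is not a line, since lines on $K_i$ pass through $x_i$, and $y\notin x_1x_2$. Take a third copy $x_3$ over $y$, independent of all this, with union $K_3$. Since $[y|x_1x_2x_3]=r>3\beta$, B\'ezout's theorem gives $\Gamma\subset K_3$.

Call a nonlinear component of $K_1\cap K_2$ \emph{simple} if the line joining $x_3$ to its general point meets $K_1\cap K_2$ nowhere else, except possibly at $x_3$. As $[x_3|x_1x_2\Gamma]=r>3\beta$, Lemma \ref{twocones} shows that $\Gamma$ is simple. A nonlinear irreducible curve has at most one point whose multiplicity exceeds half its degree. There are at most $N^{2\beta}$ components, so $x_3$ is not such a point for any of them.

Projection from $x_3$ maps the simple components lying in $K_3$ birationally onto distinct components of the base curve of $K_3$. Their total degree is therefore at most $2N^\beta$. Now (S2) gives $r\le2/3+\beta$, a contradiction.
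\end{proof}

The following lemma refines an argument of Elekes and T\'oth \cite{ET}.

\begin{lemma}\label{planes}
Let $\Pi$ be a plane through $x,y$, and suppose that $s=[\Pi|x]\le s'=[\Pi|y]$. Then $s>0$, and the following hold.
\begin{itemize}
\item[(a)] If $s<\pi$, and $\ell\subset\Pi$ is a line through $y$ determined by $y$, then $[y|\ell]\geq r-s$.
\item[(b)] If $s<r/2$, then such a line exists.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\iota=I(y;\Pi)$. Independence of $x,y$ gives $\iota\le s$, and (S1) gives $r-\iota\le2/3$. So $s>0$.

(a) We have $[\Pi|\ell]\geq s'$ and $I(\ell;\Pi)\le\iota\le s$. The dual of Lemma \ref{inc}(a) forces $[\ell|\Pi]=0$. Hence $[y|\ell]\geq[y|\Pi]\geq r-s$.

(b) Let $\Pi'$ be an independent copy of $\Pi$ over $y$, and let $\ell=\Pi\cap\Pi'$. By \eqref{cs}, $k=[y|\Pi\ell]\geq r-2\iota>0$. If $[\ell|y]>0$, the dual of Lemma \ref{inc}(b) over $y$ gives $[\ell|y\Pi]\geq\min(s',\pi)\geq s$. Since $r-\iota<\pi$, Lemma \ref{inc}(a) over $\Pi$ yields $r-\iota\geq2k+s$. Thus $3\iota\geq r+s$, contradicting $\iota\le s<r/2$.
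\end{proof}

For a line $\ell$ through $c$ with direction $\lambda$, put
$$\phi_\ell(x)=(\lambda\cdot(x-c),\ Q(x-c)).$$
The fibres of $\phi_\ell$ are the \emph{circles about $\ell$}. Outside the at most two semi-isotropic planes containing $\ell$, each circle is a smooth conic. It determines $\ell$, and it is an orbit of the one-parameter group of isometries fixing $\ell$ pointwise.

\begin{lemma}\label{circles}
Let $x\in S$, and let $C$ be the circle about a line $\ell$ through $x$. If $[x|\ell]+[x|\ell C]>4/3$, then $x$ determines $\ell$.
\end{lemma}

\begin{proof}
Put $\mu=[x|\ell C]$ and $\iota=I(x;\ell)$. Then $1/3+\iota<\mu\le2/3$, so $\mu>2\iota$. Also $[x|\ell]>2/3$, so $C$ is smooth by (S1). Suppose $[\ell|x]>0$, and take independent copies $\ell_1\neq\ell_2$ of $\ell$ over $x$, with circles $C_1\neq C_2$. Let $y=\phi_{\ell_1}(x)$, and let $\Gamma$ be the closure of $\phi_{\ell_1}(C_2)$, an irreducible curve of bounded degree. Since $C_1\cap C_2$ has at most two points,
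$$[y|\ell_1]=[x]-\iota-\mu,\qquad[y|\ell_1\Gamma]\geq[x|\ell_1C_2]\geq\mu-\iota.$$
For independent copies $\Gamma,\Gamma'$ over $y\ell_1$, inequality \eqref{cs} gives $[y|\ell_1\Gamma\Gamma']\geq3\mu-\iota-[x]>0$. So $\Gamma=\Gamma'$, that is, $[\Gamma|y\ell_1]=0$.

Let $Z$ be the irreducible surface swept out by rotating $C_2$ about $\ell_1$. It is determined by $\ell_1,\Gamma$, so
\begin{equation}\label{richZ}
[x|Z]\geq[y|\ell_1\Gamma]+[x|y\ell_1\Gamma]\geq2\mu-\iota>2/3.
\end{equation}
Let $\ell_3$ be an independent copy of $\ell_2$ over $x\ell_1\Gamma$. The three lines are independent over $x$, and $Z$ is also swept out by the circle $C_3$. We have $[x|\ell_1\ell_2C_3]\geq\mu-2\iota>0$. So infinitely many points of $C_3$ share with $x$ the property that their circle about $\ell_2$ lies in $Z$. Thus $Z$ is invariant under rotations about both $\ell_1$ and $\ell_2$, and its normals are coplanar with both lines.

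Suppose $\ell_1,\ell_2$ meet at a point $o$, possibly at infinity. Then either $Z$ is their plane, or the normals pass through $o$ and $Z$ is a sphere or a plane. Suppose instead that they are skew. The normals along a general circle about $\ell_1$ pass through a single point of $\ell_1$ and meet $\ell_2$, so the plane of that circle contains $\ell_2$. These planes are parallel, so they coincide, and $Z$ is a plane. In every case \eqref{richZ} contradicts (S1).
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Null pairs lie in rich flats}
We identify a proper flat with $\F^3$ by the first projection. Let $z=(a,c)$ and $w=(b,d)$ be a null pair in $S\times S$, with direction $\xi\in\Ka$. Call it \emph{admissible} if $[\xi|z],[\xi|w]>4/3$ and one of the following holds.
\begin{itemize}
\item[(E1)] Each of $a,b$ and $c,d$ is a pair of independent copies of a point of dimension $1$.
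\item[(E2)] The points $z,w$ lie in a proper flat $h$ and form a good pair over $h$; in particular $[\xi|zh]=[w|h]>2/3$.
\end{itemize}
This notion is symmetric in $z$ and $w$.

\begin{lemma}\label{edge}
Let $z,w$ be admissible.
\begin{itemize}
\item[(a)] No null direction determined by $z$ is orthogonal to $\xi$.
\item[(b)] For each sign there is a flat $g$ of that sign, containing $z,w$ and determined by them, with $[g|z]\le2/3$ or $[g|w]\le2/3$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose $\lambda_1\cdot(b-a)=\lambda_2\cdot(d-c)$, with $(\lambda_1:\lambda_2)$ determined by $z$. If $\lambda_2=0$, then $b$ lies in a plane determined by $z$, and $d$ on a sphere determined by $z,b$. By (S1), $[w|z]\le4/3$, which is false. The same goes for $\lambda_1=0$.

Otherwise let $\ell_1\ni a$ and $\ell_2\ni c$ have directions $\lambda_1,\lambda_2$, and let $C_1\ni b$ and $C_2\ni d$ be the circles about them. Given $z$, the point $b$ determines $C_2$ and $d$ determines $C_1$. Hence
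$$[w|z]\le[b|\ell_1]+[d|\ell_2C_2],\qquad[w|z]\le[d|\ell_2]+[b|\ell_1C_1].$$
Adding these, we may assume $[b|\ell_1]+[b|\ell_1C_1]>4/3$. By Lemma \ref{circles}, $b$ determines $\ell_1$, so $[a|b]\le2/3$ by (S2). This contradicts both (E1) and (E2).

(b) Apply Proposition \ref{field} to $S\times S$, with $e=O(N^{2/3})$, and say that $w$ comes after $z$. Case (iii) is the assertion. Case (i) contradicts $[\xi|z]>4/3$, and case (v) contradicts (a).

In case (ii), $\xi$ lies on an irreducible curve $\Gamma$ of degree $N^\gamma$ with $[\Gamma|z]+\gamma\le2/3$. It suffices to show
\begin{equation}\label{curve}
[\xi|z\Gamma]\le2/3+\gamma.
\end{equation}
Assume (E1). Then $Q(b-a)\neq0$ by (S1), so one of the two projections $\Ka\dashrightarrow\Pro^2$, say the first, is nonconstant on $\Gamma$. Let its image $\Gamma_1$ have degree $N^{\gamma_1}$. If $\xi$ lies over a singular point of $\Gamma_1$, intersecting with a polar of $\Gamma_1$ gives $[\xi|z\Gamma]\le\gamma+\gamma_1$, which is enough. Over a smooth point there are at most $N^{\gamma-\gamma_1}$ points of $\Gamma$, and Lemma \ref{cones} for the cone over $\Gamma_1$ gives \eqref{curve}.

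Assume (E2). Then $\Gamma$ lies in the plane of directions of $h$, for otherwise $[\xi|zh]\le[\Gamma|z]+\gamma\le2/3$. If $\Gamma$ is a line, \eqref{curve} follows from (S1). If not, $z$ and $\Gamma$ determine $h$, and \eqref{curve} follows from Lemma \ref{cones} over $h$.

In case (iv), project the surface to $\Pro^2$ by the first projection. If $\xi$ is isolated in its fibre, then $[\xi|z]\le[b|z]\le1$. Otherwise $b$ lies on a cone of bounded degree with vertex $a$, determined by $z$. Under (E1), Lemma \ref{cones} gives $[b|z]\le2/3$, and then $[w|z]\le4/3$ by (S1). Under (E2) it gives $[b|zh]\le2/3$. All of these are false.
\end{proof}

\begin{lemma}\label{start}
There are a proper flat $h$ and a point $w\in h\cap(S\times S)$ with $[w|h]\geq2/3+\eps$ and $[w|h]+[h|w]\geq4/3+\eps$.
\end{lemma}

\begin{proof}
Take a good pair $a,b$ of points of dimension $1$, and an independent copy $c,d$ of it over $Q(a-b)$. By \eqref{contr}, $[abcd]\geq10/3+\eps$. As the pair is good, $[\xi|z]=[w|z]\geq4/3+\eps$, and likewise with $z,w$ interchanged. Lemma \ref{edge}(b) gives a flat $h$ with, say, $[h|z]\le2/3$. Thus $[w|zh]\geq2/3+\eps$.

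Suppose $h$ is improper, lying in a product $\Pi_1\times\Pi_2$ of semi-isotropic planes. A line lies in at most two such planes. So $a,b$ determine $\Pi_1$. For the same reason, the line of Lemma \ref{planes}(b) cannot exist in $\Pi_1$ or $\Pi_2$, as it would force $s'=0$. Hence $[\Pi_1|a],[\Pi_2|d]\geq1/2$, and $[b|a\Pi_1]\le1/2$.

Let $m\ni d$ be the fibre of $h$ over $b$. It determines $\Pi_2$, so $[m|d]\geq1/2$. If $[d|m]>0$, an independent copy $d'$ of $d$ over $m$ has $[d'|d]=[m|d]+[d|m]$ and lies on the isotropic cone with vertex $d$. So $[d|m]\le1/6$ by (S1). This gives $[w|zh]\le1/2+1/6$, a contradiction. Thus $h$ is proper.

Finally, rename $z,w$ if necessary so that $[w|h]\geq[z|h]$. Then $[w|h]\geq2/3+\eps$ and $[w|h]+[h|w]\geq[z|w]\geq4/3+\eps$.
\end{proof}

\subsection{Rich isometries}\label{rich}
Put $\theta=2/3+\eps/3$. For a proper flat $h$ and a point $w\in h\cap(S\times S)$, define the \emph{weight} of $(w,h)$ to be
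$$[w|h]+\min([h|w],\theta).$$
The largest weight $\tau$ is attained. To see this, consider nonempty finite sets of incidences between $S\times S$ and proper flats, in which each flat present occurs at least $R$ times and each point present at least $T$ times, where $T\le N^\theta$. Choose one with $RT$ largest. An element of full dimension in it has weight at least $\log_NRT$. No pair has larger weight: enclose its two members in definable sets of nearly minimal size, and repeatedly discard points and flats with less than a third of the initial average number of incidences.

By Lemma \ref{start}, $\tau\geq4/3+\eps$. We derive a contradiction. Let $(w,h)$ have weight $\tau$, and put $r=[w|h]$ and $t=[h|w]$. Then $r>\theta$.

\medskip\noindent\emph{Step 1: a flat of the opposite sign.}
Choose a good pair $w,w'$ of copies of $w$ over $h$, with direction $\xi$. In the link of $w$, the line $\xi$ is incident to $h$, and $[\xi|wh]=r$. Either $[h|w\xi]=0$, or Lemma \ref{inc}(a) gives $I(\xi;h|w)\geq\min(r,\pi)\geq\theta$. In both cases
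$$k:=[w'|w]\geq[\xi|w]=r+I(\xi;h|w)\geq\tau.$$
The same holds at $w'$, so the pair is admissible.

Every line $\ell\subset h$ through $w$ satisfies
\begin{equation}\label{poor}
[w|h\ell]\le1/3,
\end{equation}
and likewise for $w'$. Otherwise, by (S1) and (S3), the two projections of $\ell$ are non-isotropic and determined by $w$. Only two null lines through $w$ have these projections. So $w$ determines $\ell$, which is orthogonal to $\xi$, contradicting Lemma \ref{edge}(a).

Let $g$ be given by Lemma \ref{edge}(b), with sign opposite to that of $h$. We may assume $t_g:=[g|w]\le2/3$. Given $h$, the flat $g$ and the plane $\Pi=g\cap h$ determine each other. By Lemma \ref{planes} over $h$ and \eqref{poor},
\begin{equation}\label{ss}
s:=[g|wh]\geq r/2>1/3,\qquad s':=[g|w'h]\geq r/2>1/3.
\end{equation}

\medskip\noindent\emph{Step 2: the point-plane theorem.}
In the link of $w$, the flats $g,h$ are an incident point and plane. If $t_g\le t$, then $[g|wh]=s>t_g/2$. If $t<t_g$, then $[h|wg]=t+s-t_g>t/2$, because $t/2+s\geq(t+r)/2>2/3$. Lemma \ref{inc}(c), or its dual, gives a line $\ell$ with $w\in\ell\subset\Pi$. It is determined by $w,g$ in the first case, and by $w,h$ in the second. In both cases $[g|w\ell]>0$. A line in a proper flat lies in only boundedly many improper flats, so $g$ is proper.

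\medskip\noindent\emph{Step 3: symmetry.}
We have $[w'|g]\geq[w'|wg]=k-t_g>\tau-\theta$. Since $(w',g)$ has weight at most $\tau$,
$$[g|w']\le\tau-[w'|g]\le\tau-k+t_g\le2/3.$$
Repeating this with $w,w'$ interchanged gives $t_g\le\tau-k+[g|w']$. Therefore $k=\tau$ and equality holds throughout:
$$[g|w']=t_g,\qquad[w|g]=[w'|g]=[w'|wg]=\tau-t_g.$$
So $w,w'$ are independent over $g$. Step 2 applies at $w'$ too, and gives a line $\ell'\subset\Pi$ through $w'$.

Call a pair $(w,h)$ of weight $\tau$ \emph{reduced} if $[h|w]\le2/3$. We have just seen that $(w,g)$ is reduced. We may therefore start again with $(w,h)$ reduced, so that $t\le2/3$ and $\tau=r+t$.

Now $\ell$ is determined both by $w,g$ and by $w,h$. Indeed, if $t_g\le t$, then $[h|w\ell]\geq[h|wg]\geq s>1/3$. Were $[\ell|wh]$ positive, Lemma \ref{inc}(a) in the link would give $t>2/3$. If $t<t_g$, argue in the same way with $[g|w\ell]\geq s$. The same applies to $\ell'$. Consequently
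\begin{equation}\label{few}
[\ell|w]=t_g-[g|w\ell]\le2/3-s,\qquad[\ell'|w']\le2/3-s'.
\end{equation}

\medskip\noindent\emph{Step 4: the vertex.}
The lines $\ell,\ell'$ are independent over $h$ and also over $g$. They are distinct by (S2), and they meet at a point $o$ of the projective closure of $\Pi$. Since $r$ and $\tau-t_g$ exceed $2/3$, property (S1) shows that Lemma \ref{meet} applies in both flats.

Suppose $\ell,\ell'$ lie in opposite rulings of a smooth quadric $Z\subset h$ determined by $h$. Choose $\tilde\ell,\tilde Z$ so that $(w,\tilde\ell,\tilde Z)$ is a copy of $(w',\ell',Z)$ over $h$. As $w\in Z\cap\tilde Z$ and $r>2/3$, property (S2) gives $\tilde Z=Z$. The well-ordering numbers the two rulings of each quadric definably, so $\tilde\ell$ is in the same ruling as $\ell'$. Thus $\ell$ and $\tilde\ell$ span a null plane, which determines $h$. By \eqref{few} and \eqref{ss},
$$\tau=r+t\le r+[\ell|w]+[\ell'|w']\le r+4/3-s-s'\le4/3,$$
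a contradiction. So $h$ determines $o$.

The situation is symmetric in $w,w'$, so assume $s'\le s$. Since $s'\le t_g\le2/3$, Lemma \ref{planes}(a) over $h$ and \eqref{poor} give
$$0<u:=[w|h\ell]\le1/3.$$

We have shown that, for \emph{every} reduced pair $(w,h)$, the point $w$ lies on a line $\ell$ with $[w|h\ell]>0$ that passes through a point determined by $h$. Apply this to the reduced pair $(w,g)$. If $w$ lay on a smooth quadric in $g$ determined by $g$, the resulting line would lie on the quadric. It would then be one of at most two lines through a point determined by $g$, and (S2) would give $[w|g]\le2/3$. This is false. So by Lemma \ref{meet}, $g$ determines $o$ as well. Therefore
\begin{equation}\label{vertex}
[o|w]=t_g-[g|wo]\le2/3-s<1/3.
\end{equation}

\medskip\noindent\emph{Step 5: counting at the vertex.}
By \eqref{perp} and (S1), $[w|o]\le5/3$. As $\ell$ is the line $ow$, we get $L:=[\ell|o]\le5/3-u$. For small $\eta>0$, enclose $\ell$ in an $o$-definable family $\mathcal L$ of at most $N^{L+\eta}$ null lines through $o$, each containing at least $N^{u-\eta}$ points of $S\times S$. By (S1), any flat, proper or not, contains $O(N)$ points of $S\times S$. So it contains $O(N^{1-u+\eta})$ lines of $\mathcal L$.

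In the link of $o$, let the flats of the same sign as $h$ be the points. Since $[\ell|h]=r-u$, the point $h$ lies on at least $N^{r-u-\eta}$ lines of $\mathcal L$. To count the points with this property, keep each line of $\mathcal L$ with probability $N^{u-1/3}$. Up to factors $N^{O(\eta)}$, Chernoff's inequality gives a subfamily with:
\begin{itemize}
\item at most $N^{L+u-1/3}\le N^{4/3}$ lines;
\item at most $N^{2/3}$ lines in any plane;
\item at least $N^{r-1/3}$ lines through each point being counted.
\end{itemize}
Since $2\pi>4/3$, Theorem \ref{gk} applies. Its term $n/k$ can be absorbed, as $r\le1$. Letting $\eta\to0$, we get
$$[h|o]\le(L+u-1/3)+2/3-2(r-1/3)=L+u+1-2r.$$
Hence $[h|o\ell]=[h|o]+(r-u)-L\le1-r$. Together with \eqref{vertex} this gives
$$\tau=r+t\le r+[o|w]+[h|o\ell]<4/3.$$
This contradiction shows that \eqref{contr} is impossible, and proves Theorem \ref{main}. \qed

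\section{Applications of Theorem \ref{main}}

\subsection{Proofs of the corollaries}
In Corollary \ref{falc}, each term of the minimum in Theorem \ref{main} is $\gg p$.

In Corollary \ref{nonull} we have $k_1=1$, so we are done if $k_2\le N^{2/3}$. Suppose $k>N^{2/3}$ points lie in a semi-isotropic plane. Take coordinates in which $Q=xy+z^2$ and the plane is $x=0$. The points have distinct $z$-coordinates, so they determine at least $k/2$ distances.

Suppose instead that $k>N^{2/3}$ points lie on an isotropic cone. The cone is the image of $\F^2$ under a quadratic map, and the distance between the images of $v,v'$ is a fixed nonzero multiple of $(v\wedge v')^2$. Our points come from vectors in distinct directions. By \cite[Theorem 13]{Ru}, they determine $\gg\min(k,p)$ distances. This proves Corollary \ref{nonull}.

The corollary covers all finite sets in $\R^3$, and more generally all finite sets in three-space over a field on which the form is anisotropic.

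\subsection{Tightness of Theorem \ref{main}}\label{tight}
For $n\le p$, the grid $\{1,\dots,n\}^3$ has $k_1\le n$, $k_2\le2n^2$ and at most $\min(3n^2,p)$ distances. So neither the exponent $2/3$ in Theorem \ref{main} nor the exponent $3/2$ in Corollary \ref{falc} can be improved.

Some hypothesis beyond that of \cite{Ru} is necessary. With $Q=xy+z^2$ and $n\le p$, take
$$S=\{(0,z^2+j,z):\ 1\le j,z\le n\}\cup\{(1,0,0)\}.$$
These $n^2+1$ points do not lie in one plane. Distances within $x=0$ have the form $(z-z')^2$, and distances from $(1,0,0)$ equal $-j$. Hence $|\Delta(S)|\le2n$.

\end{document}
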